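\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,stmaryrd,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gon}{\mathscr{G}}
\newcommand{\Mot}{\mathscr{N}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
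\newcommand{\St}{\mathrm{St}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\coLie}{\mathrm{coLie}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\para}{\boxbslash}
\newcommand{\ol}{\overline}
\newcommand{\lra}{\longrightarrow}

\title[The Goncharov Lie coalgebra beyond weight three]{Algebraic $K$-theory and the Goncharov Lie coalgebra beyond weight three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Chern character from the rational algebraic $K$-theory of a field $F$ to the Chevalley--Eilenberg complex of its Goncharov Lie coalgebra. For every field and in every weight $n$, it gives a polylogarithmic description of $K^{(n)}_{n+1}(F)$, and of $K^{(n)}_{n+2}(F)$ modulo multiples of $K_4^{(2)}(F)$. The case $n=3$ is a theorem of Kupers, Rudenko, and Sierra. If $K_4^{(2)}(F)=0$ we obtain a similar description of $K^{(n)}_{n+3}(F)$, which completes weight $4$. Under Beilinson--Soul\'e vanishing the Chern character is injective in all weights and degrees, and we reduce its surjectivity to a statement about polylogarithms alone.
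\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a field $F$ and tensor all abelian groups with $\Q$. Block sum makes the chains on the groups $\GL_n(F)$ into an $E_\infty$-algebra. From its $E_\infty$-homology, Kupers, Rudenko, and Sierra \cite{KRS1} extracted the \emph{Goncharov Lie coalgebra}
\[\Gon(F)=\bigoplus_{n\geq 1}\Gon_n(F),\qquad \Gon_n(F)=H^{E_\infty}_{n,2n-1}(\mathbf{BGL}(F)_\Q).\]
They presented it by generators, the correlators $\Cor(x_0,\ldots,x_n)$, and explicit relations. It contains the classical polylogarithms $\Li_n(x)=-\Cor(1,0,\ldots,0,x)$. Write $H^i(\Gon(F))_n$ for the weight $n$ part of its Chevalley--Eilenberg cohomology and $K^{(n)}_d(F)$ for the weight $n$ Adams eigenspace of $K_d(F)$.

\begin{conjecture*}[{\cite[Conjecture A.b]{KRS1}}]
$K^{(n)}_{2n-i}(F)\cong H^i(\Gon(F))_n$ whenever $1\leq i\leq n$.
\end{conjecture*}

We will organise the cases of this conjecture by their \emph{excess} $n-i$, which measures the distance from Milnor $K$-theory.

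\subsection{$K$-groups of small excess}

Excess $0$ and weight $2$ are due to Suslin \cite{Sus84,Sus90}. Bolbachan \cite{Bol} treated excess $1$ in characteristic zero, working with Goncharov's polylogarithmic complex. Weight $3$ is the subject of \cite[Theorem B]{KRS1}, and the conjecture is proved for number fields in \cite{KRS2}. In weight $4$, Goncharov and Rudenko \cite{GR} constructed maps from $K$-theory to the cohomology of the polylogarithmic complex, and conjectured that these induce isomorphisms on a graded piece of the rank filtration.

Our first result covers excess at most $3$, in all weights and all characteristics.

\begin{atheorem}\label{thm:A}
For every field $F$ there are maps $\ch\colon K^{(n)}_{2n-i}(F)\to H^i(\Gon(F))_n$, linear over Milnor $K$-theory, with the following properties.
\begin{enumerate}
\item For $n\geq 2$, the map $\ch\colon K^{(n)}_{n+1}(F)\to H^{n-1}(\Gon(F))_n$ is an isomorphism.
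\item For $n\geq 3$, the following sequence is exact:
\[K_4^{(2)}(F)\otimes K^M_{n-2}(F)\lra K^{(n)}_{n+2}(F)\overset{\ch}\lra H^{n-2}(\Gon(F))_n\lra 0.\]
\item If $K_4^{(2)}(F)=0$, then for $n\geq 4$ the following sequence is exact:
\[\begin{matrix}K_5^{(2)}(F)\otimes K^M_{n-2}(F)\\ {}\oplus K_6^{(3)}(F)\otimes K^M_{n-3}(F)\end{matrix}\lra K^{(n)}_{n+3}(F)\overset{\ch}\lra H^{n-3}(\Gon(F))_n\lra 0.\]
\end{enumerate}
The unlabelled maps are products in $K$-theory.
\end{atheorem}

Taking $n=3$ gives the statement of \cite[Theorem B]{KRS1}. The groups $K_4^{(2)}$, $K_5^{(2)}$, $K_6^{(3)}$ vanish if the Beilinson--Soul\'e conjecture holds. Whenever these three groups vanish for $F$, we obtain the conjecture above for $n\leq 4$, and more generally for $n-i\leq 3$. This applies for instance to $F=k(t)$ with $k$ a global field, by \cite{Bor,Har} and localisation.

For $m\geq 2$, let $B_m(F)\subseteq\Gon_m(F)$ be the span of the $\Li_m(x)$ with $x\neq 0,1$. For $m=2,3$ these are the usual Bloch groups \cite[Theorem C.c]{KRS1}. In excess at most $2$, and in all degrees for $n=4$, one may replace the Chevalley--Eilenberg complex in Theorem \ref{thm:A} by the polylogarithmic complex
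\begin{equation}\label{eq:pol}
B_n(F)\lra B_{n-1}(F)\otimes F^\times\lra\cdots\lra B_2(F)\otimes\Lambda^{n-2}F^\times\lra\Lambda^nF^\times,
\end{equation}
see Corollary \ref{cor:pol}.

\subsection{Arbitrary excess}

Theorem \ref{thm:A} is deduced from a general statement, which involves two conditions on $F$ depending on an integer $e\geq 1$.
\begin{itemize}
\item[$(\mathrm{V}_e)$] $K^{(m)}_d(F)=0$ for $m\geq 2$ and $2m\leq d<m+e$.
\item[$(\mathrm{D}_e)$] For $m\geq 2$ and $m-i\leq e$, the group $H^i(\Gon(F)/\Gon_1(F))_m$ vanishes if $i\geq 2$ and is contained in $B_m(F)$ if $i=1$.
\end{itemize}
The first is a finite part of the Beilinson--Soul\'e conjecture. It is vacuous for $e\leq 2$, and $(\mathrm{V}_3)$ says that $K_4^{(2)}(F)=0$. The second is a finite part of Goncharov's freeness conjecture \cite{Gon95}, \cite[\S 1.1]{GR}, stated for $\Gon(F)$. It concerns an explicitly presented Lie coalgebra and does not mention $K$-theory.

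\begin{atheorem}\label{thm:B}
Suppose that $F$ satisfies $(\mathrm{V}_e)$ and let $n>e$.
\begin{enumerate}
\item The kernel of $\ch\colon K^{(n)}_{n+e}(F)\to H^{n-e}(\Gon(F))_n$ is $\sum_{m=2}^e K^{(m)}_{m+e}(F)\cdot K^M_{n-m}(F)$.
\item If $F$ also satisfies $(\mathrm{D}_e)$, then this map is surjective.
\end{enumerate}
\end{atheorem}

Thus Beilinson--Soul\'e vanishing for $F$ makes $\ch$ injective in all weights and degrees, and together with the freeness conjecture for $\Gon(F)$ it implies all of \cite[Conjecture A.b]{KRS1}. We do not prove $(\mathrm{D}_e)$ for $e\geq 4$, so that conjecture remains open in general.

\begin{remark*}
Injectivity cannot be had without a vanishing hypothesis. Suppose $0\neq\alpha\in K_d^{(m)}(F)$ with $d\geq 2m>0$. Then $\ch(\alpha)=0$ for degree reasons, so $\ch$ kills the class $\alpha\cdot\{t_1,\ldots,t_r\}$ over $F(t_1,\ldots,t_r)$. This class has iterated residue $\pm\alpha$, and it lies in the range $i\geq 1$ for large $r$.
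\end{remark*}

\subsection{Specialisation and the structure of $\Gon_4(F)$}

To verify $(\mathrm{D}_3)$ we must compute with correlators whose arguments are not distinct. Declare a correlator with all arguments equal to be zero. Theorem C.b of \cite{KRS1} gives the formula
\begin{equation}\label{eq:cob}
\delta\,\Cor(x_0,\ldots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,x_{j+1},\ldots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\ldots,x_{j+n}),
\end{equation}
with indices modulo $n+1$, for distinct arguments. The first two parts of the next theorem confirm expectations stated in \cite[\S 5.3, \S 10.5]{KRS1}.

\begin{atheorem}\label{thm:C}
The following hold for every field $F$.
\begin{enumerate}
\item A discrete valuation on $F$ with a chosen uniformiser and residue field $k$ induces a specialisation map $\Gon(F)\to\Gon(k)$.
\item Formula \eqref{eq:cob} is valid for arbitrary arguments.
\item Condition $(\mathrm{D}_3)$ holds. In particular, $0\to B_4(F)\to\Gon_4(F)\to\Lambda^2B_2(F)\to 0$ is exact.
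\end{enumerate}
\end{atheorem}

Part (3) rests on the weight $4$ theorem of Goncharov and Rudenko, recalled as Theorem \ref{thm:GR}, which builds on an identity of Gangl \cite{Gan}. What we prove is that their relation follows from the defining relations of $\Gon_4(F)$. Parts (1) and (2) of Theorem \ref{thm:A} do not use their theorem.

\subsection{Outline of the proof of Theorem \ref{thm:B}}

The vanishing line of Galatius, Kupers, and Randal-Williams \cite{GKRW} produces Chern classes with values in the Chevalley--Eilenberg algebra $\Gamma$ of $\Gon(F)$. The construction is a variant of the Koszul truncation of \cite{KRS2} in which the stabilisation class is kept as a polynomial variable. The resulting Chern character is defined on all of $K$-theory, whereas the refined edge homomorphisms of \cite{KRS2} are defined on graded pieces of the rank filtration. Once the Beilinson--Soul\'e groups are killed, the motivic Chern classes factor through $\Gamma$, and this bounds the kernel of $\ch$. The argument is in the spirit of Suslin's retraction onto Milnor $K$-theory \cite{Sus84}.

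For surjectivity we use that $\ch$ is linear over $\Lambda^*F^\times$ at the level of complexes. Tensoring this algebra away turns $\Gamma$ into the Chevalley--Eilenberg algebra of $\Gon(F)/\Gon_1(F)$. By $(\mathrm{D}_e)$ it then suffices to lift the classical polylogarithms. We do so in every weight, using an explicit relation in the infinite Steinberg module.

\section{The Chern character}\label{sec:chern}

In this section we construct $\ch$ and prove the first part of Theorem \ref{thm:B}.

\begin{convention}
All groups in the theorems vanish for finite fields, so we assume $F$ is infinite and usually omit it. An \emph{algebra} is a commutative dg-algebra $B=\bigoplus_{n\geq 0}B(n)$ over $\Q$ with an additional \emph{weight} grading and $B(0)=\Q$. These model $E_\infty$-algebras, and mapping spaces and indecomposables $\cot(B)$ are derived. An element of weight $n$ and homological degree $d$ has \emph{codegree} $2n-d$ and \emph{excess} $d-n$. We write $H^i(B)_n$ for the homology in weight $n$ and codegree $i$.
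\end{convention}

\subsection{Four algebras}

Let $R$ be the algebra with $R(n)\simeq C_*(\mathrm{B}\GL_n)$ for $n\geq 0$. The group $P=\mathrm{B}F^\times$ acts on it by scaling \cite[\S 6.1]{KRS1}. By \cite{GKRW} and \cite[\S 4.2]{KRS1}, its minimal model is generated by a class $\sigma$ of weight $1$ and degree $0$, by $\Gon$ in codegree $1$, and by further classes of codegree $\leq 0$. The component $\Gon\to\Lambda^2\Gon$ of the differential is the cobracket.

Let $\Gamma=(\Lambda^*\Gon,\delta)$ be the Chevalley--Eilenberg algebra, with $\Gon$ in codegree $1$, so that $H^i(\Gamma)_n=H^i(\Gon)_n$. Let $\Lambda=\Lambda^*F^\times$ be the subalgebra generated by $\Gon_1=F^\times$.

Let $\Mot$ be a minimal model of the motivic cohomology algebra $\bigoplus_n\mathrm{R}\Gamma(\operatorname{Spec}F,\Q(n))[2n]$. The usual Chern character identifies $K^{(n)}_{2n-i}$ with $H^i(\Mot)_n$, compatibly with products \cite{Lev,Rio}. The homology of $\Mot$ vanishes in negative excess and is $K^M_*$ in excess $0$. Moreover $\Mot(1)=F^\times[1]$, so $\Mot$ contains $\Lambda$.

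For a dg $\Lambda$-module $M$ put $\ol M=M\otimes^{\mathbb{L}}_\Lambda\Q$. For example, $\ol\Gamma$ is the Chevalley--Eilenberg algebra of $\Gon/\Gon_1$.

\begin{lemma}\label{lem:nakayama}
Let $M$ be a dg $\Lambda$-module graded by nonnegative weights. Then $H(M)$ is concentrated in excess $>e$ if and only if $H(\ol M)$ is.
\end{lemma}

\begin{proof}
The Koszul resolution of $\Q$ filters $\ol M$ with graded pieces $M\otimes\Sym^l(F^\times[2])$, where the second factor has codegree $0$ and excess $l$. The powers of the augmentation ideal of $\Lambda$ filter $M$ with graded pieces $\ol M\otimes\Lambda(l)$, where the second factor has excess $0$. Both filtrations are finite in each weight.
\end{proof}

\subsection{Chern polynomials}\label{sec:polynomials}

Let $B$ be an algebra under $\Lambda$ without homology in negative excess. Let $B_\bullet$ be the simplicial graded commutative ring of degree zero cycles in $B\otimes\Omega^*(\Delta^\bullet)$, so that $B_\bullet(n)\simeq\Omega^\infty B(n)$. The product $\widehat B=\prod_nB_\bullet(n)$ is equivalent to $B$ as a spectrum, because the connectivity of $B(n)$ tends to infinity.

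Adjoin a variable $\sigma$ of weight $1$ and let $\Mon(B)\subset B_\bullet[\sigma]$ be the multiplicative monoid of monic homogeneous polynomials. Newton's identities define a homomorphism to the additive group of $\widehat B$, given in terms of formal roots by
\[\nu\colon\Mon(B)\lra\widehat B,\qquad\textstyle\prod_j(\sigma+x_j)\longmapsto\sum_j\exp(x_j).\]
The simplicial group $P_\Q=\Lambda_\bullet(1)$ is the rationalisation of $P$. It acts on $B_\bullet[\sigma]$ by the translations $\sigma\mapsto\sigma+a$, and $\nu$ turns these into multiplication by $\exp(a)$. The ring map $\exp\colon\Q[P_\Q]\to\widehat\Lambda$ is an equivalence, since both homotopy rings are exterior on $\pi_1=F^\times$. We use it to identify rational spectra with $P$-action with $\Lambda$-modules that carry no weight grading. Then $\widehat B$ corresponds to the $\Lambda$-module $B$, and homotopy orbits $(-)_{hP}$ correspond to $\ol{(-)}$.

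\begin{definition}
A \emph{Chern polynomial} with values in $B$ is a map of algebras $c\colon R\to B[\sigma]$ preserving the class of $\sigma$. Equivalently, it is a graded $E_\infty$-map $\bigsqcup_n\mathrm{B}\GL_n\to\Mon(B)$. Composing with $\nu$ and group completing gives a map of spectra
\[\ch^c\colon K\lra B,\]
where $K$ is the rationalised $K$-theory spectrum of $F$.
\end{definition}

This construction is natural in $B$. If $c$ is $P$-equivariant, then $\ch^c$ is a map of $\Lambda$-modules. We need two examples.

\begin{proposition}\label{prop:q}
Sending the generators of codegree $\leq 0$ of the minimal model to zero defines a Chern polynomial $q\colon R\to\Gamma[\sigma]$. It is canonically $P$-equivariant.
\end{proposition}

\begin{proof}
A product of at least two of the generators $\sigma$ and $\Gon$ has codegree $\geq 2$, with equality only on $\Lambda^2\Gon$. The differential is decomposable and raises codegree by one. Hence the generators of codegree $\leq 0$ generate a dg-ideal, with quotient $\Gamma[\sigma]$.

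The algebra $R$ is obtained from $\Q[\sigma]$ by attaching cells of weight $n$ and dimension $d\geq 2n-1$, and $\Gamma[\sigma](n)$ has no homology above degree $2n-1$. So the space of extensions of a map to $\Gamma[\sigma]$ over such a cell is discrete. Let $X$ be the component of $q$ in $\Map(R,\Gamma[\sigma])$. We have shown that evaluation at $\sigma$ gives a map $X\to\sigma+P_\Q$ with discrete homotopy fibres. Translating $q$ provides a section, so this map is an equivalence, and $X$ is a $P_\Q$-torsor.

The action of $P$ on $R$ induces an action on $X$ commuting with that of $P_\Q$. This amounts to a map of groups $P\to P_\Q$ together with an equivariant structure on $q$. Such a map of groups is determined, up to contractible choice, by its effect on $\pi_1$. Looking in weight $1$, we see that it is the rationalisation.
\end{proof}

The second example is the total motivic Chern class. Its coherent multiplicativity goes back in topology to \cite{BLLMM}, and is treated motivically in \cite{Kam}. We need a graded and equivariant form, so we give the construction.

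\begin{proposition}\label{prop:c}
There is a $P$-equivariant Chern polynomial $c\colon R\to\Mot[\sigma]$ for which $\ch^c$ induces the usual Chern character. In particular, $\ch^c\colon K\to\Mot$ is an equivalence of $\Lambda$-modules.
\end{proposition}

\begin{proof}
For a smooth $F$-scheme $X$ put $\Mot_X=\bigoplus_n\mathrm{R}\Gamma(X,\Q(n))[2n]$. For a vector bundle $V$ of rank $r$ on $X$, let $T(V)$ be the cohomology of $\Q(r)[2r]$ on $V$ with supports in the zero section. External products make $T$ lax symmetric monoidal for direct sum, compatibly with the restriction $T(V)\to\Mot_X(r)$ to the zero section. By the Thom isomorphism, $\Omega^\infty T(V)$ is the discrete space $H^0(X,\Q)$. Thom classes are natural and multiplicative \cite[\S 4]{Voe}, and by discreteness they are coherently so. Thus the Euler class is a graded $E_\infty$-map $\mathrm{Vect}(X)\to\Omega^\infty\Mot_X$, natural in $X$. By taking limits it extends to the stack $X=\mathrm{B}\mathbb{G}_m$.

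The group $P=\mathrm{B}\mathbb{G}_m(F)$ acts on this stack by translation, and $V\mapsto V\otimes\mathscr{O}(1)$ is an equivariant symmetric monoidal functor $\mathrm{Vect}(F)\to\mathrm{Vect}(\mathrm{B}\mathbb{G}_m)$. We obtain an equivariant map $R\to\Mot_{\mathrm{B}\mathbb{G}_m}$.

As $\mathrm{B}\mathbb{G}_m$ has the motivic cohomology of $\mathbb{P}^\infty$, each representative of $c_1(\mathscr{O}(1))$ gives an equivalence of $\Mot$-algebras $\Mot[\sigma]\simeq\Mot_{\mathrm{B}\mathbb{G}_m}$. These representatives form a $P_\Q$-torsor. As in Proposition \ref{prop:q}, the equivalence is therefore equivariant for translation. Finally, the Euler class of $V\otimes\mathscr{O}(1)$ is $\sum_jc_j(V)\sigma^{r-j}$, so $\nu$ produces the usual Chern character.
\end{proof}

\begin{definition}
The $\Lambda$-module $\Mot$ is cofibrant, so $\ch^q\circ(\ch^c)^{-1}$ is represented by a $\Lambda$-linear chain map $\Mot\to\Gamma$. Its components $\Mot(n)\to\Gamma(n)$ form a weight-preserving $\Lambda$-linear chain map
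\[\ch\colon\Mot\lra\Gamma.\]
The maps in Theorems \ref{thm:A} and \ref{thm:B} are the induced maps on homology.
\end{definition}

The equivariant structures above are canonical, and the representative of $c_1(\mathscr{O}(1))$ can be chosen over the prime field. Hence $\ch$ and $\ol\ch$ commute, on homology, with field extensions.

\subsection{The kernel of the Chern character}

Let $I_e\subseteq H(\Mot)$ be the $K^M_*$-submodule generated by the groups $K^{(m)}_{m+e}$ with $2\leq m\leq e$, that is, by the classes of excess $e$ and codegree $\leq 0$. Condition $(\mathrm{V}_e)$ says that in positive weights there are no classes of codegree $\leq 0$ and smaller excess.

\begin{lemma}\label{lem:flat}
There is a map of algebras $\kappa\colon\Mot\to\Mot^\flat$ such that $\Mot^\flat(1)=F^\times[1]$ and $\Mot^\flat(n)$ is concentrated in codegrees $\geq 1$ for all $n\geq 1$. If $(\mathrm{V}_e)$ holds, then $\kappa_*$ is bijective in excess $<e$, and in excess $e$ it is surjective with kernel contained in $I_e$.
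\end{lemma}

\begin{proof}
Put $A_1=\Mot$. For $n\geq 2$ let $A_n=A_{n-1}\otimes\Sym(Z_n)$, where the differential maps $Z_n$ isomorphically to a space of cycles representing $H^{\leq 0}(A_{n-1})_n$. The colimit $A$ has no homology of codegree $\leq 0$ in positive weights. In each positive weight, take all elements of $A$ of codegree $\geq 2$, together with a complement of the boundaries in codegree $1$. With the unit, these form a quasi-isomorphic subalgebra $\Mot^\flat\subseteq A$.

We prove the last assertion for each map $\Mot\to A_n$, by induction. If it holds for $A_{n-1}$, then $(\mathrm{V}_e)$ shows that $Z_n$ has excess $\geq e+1$. The quotient $A_n/A_{n-1}$ is filtered by the complexes $A_{n-1}\otimes\Sym^k(Z_n)$ with $k\geq 1$. So its homology lies in excess $\geq e+1$, and in excess $e+1$ it is spanned by classes $a\otimes z$ with $a\in K^M_*$ and $z\in Z_n$. The connecting map sends such a class to $\pm a\cdot dz$. By induction $dz$ comes from a class in $H(\Mot)$ of excess $e$ and codegree $\leq 0$, as required.
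\end{proof}

\begin{proposition}\label{prop:retraction}
There is a map $\phi\colon\Gamma\to\Mot^\flat$ of algebras under $\Lambda$ with $\phi_*\circ\ch=\kappa_*$ on homology.
\end{proposition}

\begin{proof}
Represent $\kappa[\sigma]\circ c\colon R\to\Mot^\flat[\sigma]$ by a strict map out of the minimal model. In positive weights the target vanishes in codegrees $\leq 0$, and its codegree $1$ part lies in $\Mot^\flat$. Its part of weight $1$ and codegree $2$ is spanned by $\sigma$. The strict map is therefore of the form $\phi[\sigma]\circ q$. Here $\phi$ is the identity in weight $1$, since $c_1$ induces the identity of $H_1(\GL_1)=F^\times$. Naturality of the construction in \S\ref{sec:polynomials} gives $\phi_*\circ\ch^q=\kappa_*\circ\ch^c$. Now restrict to $K^{(n)}_*$ and take the component of weight $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (1)]
In excess $e$ we have $\ker(\ch)\subseteq\ker(\kappa_*)\subseteq I_e$. Conversely, $\Gamma$ vanishes in positive weight and codegree $\leq 0$, and $\ch$ is $\Lambda$-linear, so $\ch(I_e)=0$.
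\end{proof}

\section{Lifting classical polylogarithms}\label{sec:lifting}

In this section we prove the following proposition, and deduce the second part of Theorem \ref{thm:B}.

\begin{proposition}\label{prop:lift}
For $n\geq 2$ and $x\in F\setminus\{0,1\}$, the element $\Li_n(x)$ lies in the image of $\ol\ch\colon H^1(\ol\Mot)_n\to H^1(\ol\Gamma)_n\subseteq\Gon_n$.
\end{proposition}

Motivic lifts of classical polylogarithms were constructed by Beilinson--Deligne \cite{BD} and de Jeu \cite{dJ}. We need a lift whose image can be computed in $\Gon_n$ itself, and we will build it from Steinberg modules.

\subsection{Algebras from Lie coalgebras}

Let $\mathscr{V}$ be the category of those functors from the groupoid of finite-dimensional $F$-vector spaces to chain complexes on which scalars act trivially. As in \cite[\S 2.1]{KRS1} it has two tensor products,
\[(X\boxplus Y)(V)=\bigoplus_{A\oplus B=V}X(A)\otimes Y(B),\qquad(X\para Y)(V)=\bigoplus_{A\subseteq V}X(A)\otimes Y(V/A),\]
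and the isomorphisms $B\cong V/A$ give a map $\zeta\colon X\boxplus Y\to X\para Y$. Commutative algebras and Lie coalgebras are taken with respect to $\boxplus$, and a $\para$-product of commutative algebras is again one. The functor $\dim_!$ with $(\dim_!X)(n)=C_*(\GL_n;X(F^n))$ is symmetric monoidal, and it sends $\zeta$ to an equivalence \cite[\S 4.4.2]{KRS1}. Since scalars act trivially, it takes values in objects with $P$-action, and $(\dim_!X)(n)_{hP}=C_*(\PGL_n;X(F^n))$.

Call a dg Lie coalgebra $L$ in $\mathscr{V}$ \emph{admissible} if $L(0)=0$ and $\zeta\circ\delta=0$. The infinite Steinberg modules $\St^\infty$, with $\St^\infty(V)$ in degree $2\dim V$, are an example \cite[\S 2.5]{KRS1}.

\begin{proposition}\label{prop:RL}
There is a functor $L\mapsto R(L)$ from admissible Lie coalgebras to algebras with $P$-action, with equivariant equivalences $R(\St^\infty)\simeq R$ and, naturally in $L$,
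\[\cot R(L)\simeq\Sigma^{-2}\dim_!L.\]
\end{proposition}

\begin{proof}
Let $S=\Sym(\Sigma^{-1}L)$ be the Chevalley--Eilenberg algebra of $L$ in $\mathscr{V}$. Following \cite[\S 2.7]{KRS1}, declare its generators to be primitive. This defines a counital coassociative map of graded algebras $\Delta\colon S\to S\para S$. On generators, $\Delta d-d\Delta$ is a multiple of $\zeta\circ\delta$, so $\Delta$ is a chain map. We obtain a cosimplicial commutative algebra $[p]\mapsto S^{\para p}$ in $\mathscr{V}$, whose normalisation vanishes on $V$ for $p>\dim V$. Let $Q(L)$ be its Thom--Whitney totalisation, and set
\[R(L)=\dim_!Q(L)\simeq\mathrm{Tot}\,H^\bullet,\qquad H^p=\dim_!(S^{\para p}).\]

In each weight, the Harrison complex computing $\cot$ is a finite extension of natural summands of tensor powers of the augmentation ideal. The normalisation of $H^\bullet$ is bounded in each weight, so the Eilenberg--Zilber theorem gives $\cot R(L)\simeq\mathrm{Tot}\cot H^\bullet$. As $\dim_!$ inverts $\zeta$, we have $H^p\simeq(H^1)^{\otimes p}$. Hence $\cot H^p\simeq(\cot H^1)^{\oplus p}$, with codegeneracies the projections, and $\mathrm{Tot}\cot H^\bullet\simeq\Sigma^{-1}\cot H^1$. Since $S$ is quasi-free on $\Sigma^{-1}L$, we have $\cot H^1\simeq\Sigma^{-1}\dim_!L$.

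For $L=\St^\infty$, the map from $S$ to the Steinberg modules $\St$ is a quasi-isomorphism compatible with products and coproducts \cite[\S 2.7]{KRS1}. The normalisation of $\St^{\para\bullet}(V)$ has homology $\Q$, in degree $0$, spanned by any complete flag \cite[\S 2.3]{KRS1}. Products concatenate flags. So $Q(\St^\infty)$ is quasi-isomorphic, as a commutative algebra in $\mathscr{V}$, to the constant functor $\Q$, which $\dim_!$ sends to $R$.
\end{proof}

For $L=\St^\infty$, the proof identifies $H^\bullet$ with the \v{C}ech conerve of $R\to\Q$. It thus identifies the homology of $\Sigma\cot R$ with the indecomposables of the Hopf algebra $H_*(\GL;\St)$. This is the description from which \cite[\S 4.5, \S 5]{KRS1} obtains the presentation and cobracket of $\Gon_n=H_1(\GL_n;\St^\infty(F^n))$.

\subsection{A cyclic relation in the infinite Steinberg module}

We recall the formal correlators of \cite[\S 5.1]{KRS1}. The space $\FC(V)$ is spanned by symbols $[u_0:\cdots:u_n]$ for affine bases of $V$, modulo translation, cyclic symmetry, and shuffles. It has a cobracket of the form \eqref{eq:cob}, which satisfies $\zeta\circ\delta=0$, and $\FC\to\St^\infty$ is a surjection of Lie coalgebras. The $\GL(V)$-module $\FC(V)$ is projective, with vanishing coinvariants if $\dim V\geq 2$. Let $L_0$ be the quotient of $\FC$ by the action of the scalars. It is admissible, and $L_0(V)=\Q$ for a line $V$.

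Fix $x\in F\setminus\{0,1\}$. A \emph{helix} in an $n$-dimensional space $V$ is a sequence $v=(v_j)_{j\in\Z}$ such that $v_1,\ldots,v_n$ is a basis and $v_{j+n}=xv_j$, taken up to shifting indices and multiplying by a common scalar. (The lines through the $v_j$ and the $v_{j+1}-v_j$ form the configuration on which Goncharov's Grassmannian polylogarithm reduces to a classical one \cite{Gon05}.) If $I$ is an interval of fewer than $n$ integers, deleting the terms indexed by $I+n\Z$ leaves a helix $v\setminus I$ in a subspace. Define elements of $L_0$ by
\[C_{a,b}=[v_a:\cdots:v_b],\qquad M(v)=\sum_{j\bmod n}C_{j,j+n},\qquad N(v)=\sum_{j\bmod n}[0:v_{j+1}:\cdots:v_{j+n}].\]
The entries of $C_{j,j+n}$ form an affine basis because $x\neq 1$.

\begin{lemma}\label{lem:helix}
For $X=M$ and for $X=N$ we have
\begin{equation}\label{eq:helix}
\delta X(v)=\sum_{a\bmod n}\ \sum_{a<b<a+n}C_{a,b}\wedge\Big(X\big(v\setminus(a,b]\big)-X\big(v\setminus[a,b)\big)\Big).
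\end{equation}
Consequently $M(v)$ and $N(v)$ have the same image in $\St^\infty(V)$.
\end{lemma}

\begin{proof}
The terms of \eqref{eq:cob} correspond to cuts of a polygon from a vertex to a nonadjacent edge. In $\delta N(v)$, the cuts from the vertex $0$ contribute
\[\sum_{j\bmod n}\ \sum_{j<k<j+n}[0:v_{j+1}:\cdots:v_k]\wedge[0:v_{k+1}:\cdots:v_{j+n}].\]
This vanishes, because $(j,k)\mapsto(k,j+n)$ exchanges the two factors. Every other cut splits off some $C_{a,b}$. If it starts at $v_a$, it deletes $(a,b]$ from the other factor and has sign $+$. If it starts at $v_b$, it deletes $[a,b)$ and has sign $-$. After either deletion, the $n-(b-a)$ windows $[j+1,j+n]$ containing $[a,b]$ become exactly the windows of the smaller helix. This proves \eqref{eq:helix} for $N$.

For $M$, put $T_j=\sum_{j<k<j+n}C_{j,k}\wedge C_{k,j+n}$. As before, $\sum_jT_j=0$. We have
\[\delta C_{j,j+n}=T_j+\sum_{\substack{[a,b]\subsetneq[j,j+n]\\ a<b}}C_{a,b}\wedge\big(C_{j,j+n}\setminus(a,b]-C_{j,j+n}\setminus[a,b)\big),\]
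where now only the indicated entries are deleted. Indeed, the cuts ending on the edge from $v_{j+n}$ to $v_j$ contribute $-T_j$; the sum counts these twice and all other cuts once. For fixed $[a,b]$, sum over $b-n\leq j\leq a$. The first deletion gives $M(v\setminus(a,b])+C_{b-n,a}$ and the second gives $M(v\setminus[a,b))+C_{b,a+n}$. The two extra terms differ by the action of the scalar $x$, so they cancel.

The last claim is clear for $n=1$. It follows in general by induction, since the symbol on $\St^\infty(V)$ is injective \cite[\S 2.6]{KRS1}, and hence so is $\delta$ for $\dim V\geq 2$.
\end{proof}

We now adjoin this relation as a cell. Let $L(V)=L_0(V)\oplus L_1(V)$, where $L_1(V)$ sits in degree $2\dim V+1$ and has a basis element $W(v)$ for each helix in $V$ if $\dim V\geq 2$. For $\dim V=1$ put $W(v)=0$. Set $dW(v)=M(v)-N(v)$, and define $\delta W(v)$ by \eqref{eq:helix} with $X=W$.

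\begin{lemma}\label{lem:admissible}
$L$ is an admissible dg Lie coalgebra, and sending $L_1$ to zero defines a map $L\to\St^\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:helix}, both $\delta$ and $L\to\St^\infty$ are chain maps.

For the co-Jacobi identity, apply \eqref{eq:helix} twice. For $X=N$ or $X=W$, the co-Jacobi expression of $X(v)$ takes the form $\sum_J\omega_J\wedge X(v_J)$. Here $v_J$ is the subhelix indexed by a nonempty subset $J\subset\Z/n$, and $\omega_J\in\Lambda^2L_0$ does not depend on $X$. The factors of $\omega_J$ are supported on spans of differences of vectors from a window of $n$ consecutive $v_j$, and such a span contains none of the $v_j$. So different $J$ contribute to different summands of $(\Lambda^3L)(V)$.

Next, $N(v)\neq 0$ for every helix. Indeed, $L_0(V)$ is a direct sum over unordered affine bases up to translation and scaling, and its generators are nonzero as their symbols are. The terms of $N(v)$ lie in different summands, since for $n\geq 2$ the $j$th simplex has an edge parallel to $v_{k+1}-v_k$ precisely when $k\not\equiv j \bmod n$. The co-Jacobi identity for $N(v)$ therefore forces all $\omega_J$ to vanish, and this gives the identity for $W(v)$.

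It remains to see that $\zeta\delta W(v)=0$. First consider the terms with $C_{a,b}$ on the subspace. In the quotient $v_a=v_b$, so the helices $v\setminus(a,b]$ and $v\setminus[a,b)$ coincide there and the terms cancel. Next consider the terms with $W(v\setminus(a,b])$ on the subspace. As $(a,b]=[a+1,b+1)$, the other factor is $\pm(C_{a,b}-C_{a+1,b+1})$. In the quotient $v_a=v_{b+1}=0$, so this vanishes by cyclic symmetry.
\end{proof}

\begin{lemma}\label{lem:cells}
The homology of $\cot R(L)(n)_{hP}$ is one-dimensional, in degree $0$ if $n=1$ and in degree $2n-1$ if $n\geq 2$. In the latter case a generator maps to $\Li_n(x)$ in $H_{2n-1}(\cot R(n)_{hP})=\Gon_n$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:RL} the complex in question is $\Sigma^{-2}C_*(\PGL_n;L(F^n))$, so the case $n=1$ is clear. For $n\geq 2$, the $\PGL_n$-module $L_0(F^n)$ is projective with vanishing coinvariants. The group $\PGL_n$ acts transitively on helices with finite stabilisers, so $L_1(F^n)$ is projective with coinvariants $\Q$.

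Up to sign, the generator $W(v)$ maps to the class of the relation $M(v)-N(v)$. By \cite[\S 5.2.2]{KRS1}, the class in $\Gon_n$ of a relation among formal correlators is computed by applying any nonzero functional $h$ to all entries. Choose $h(v_0)=1$ and $h(v_1)=\cdots=h(v_{n-1})=0$. Then $C_{0,n}$ gives $\Cor(1,0,\ldots,0,x)=-\Li_n(x)$. Every other term has a single nonzero entry, and vanishes by the shuffle relations.
\end{proof}

\subsection{Surjectivity}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
For an algebra $R'$ over $R$, let $K(R')$ be the derived indecomposables of the underlying ungraded algebra, for the augmentation sending $\sigma$ to $1$. Weight induces a natural increasing filtration $K_{\leq m}(R')$ with graded pieces $\cot R'(m)$, and $K(R)=K$; see \cite[\S 9]{KRS1}. By Lemma \ref{lem:cells}, $K_{\leq n-1}(R(L))_{hP}$ has no homology in degree $2n-2$. So the generator in weight $n$ lifts to $K_{\leq n}(R(L))_{hP}$. Its image is a class $y\in H_{2n-1}(K_{\leq n}(R)_{hP})$ which projects to $\Li_n(x)\in\Gon_n$.

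To compute the Chern character of $y$, let $D=\Q\oplus\Gon_n[2n-1]$ be the square-zero quotient of $\Gamma$. As $D(1)=0$, the group $P$ acts trivially on $D[\sigma]$. Setting $\sigma=1$ in the composite $R\to\Gamma[\sigma]\to D[\sigma]$ gives a derivation, and hence an equivariant map $\theta\colon K\to\Gon_n[2n-1]$. This derivation vanishes in weights $<n$, so on $K_{\leq n}(R)$ the map $\theta$ is the projection through $\cot R(n)$. On the other hand, $\theta$ is the group completion of the $n$th coefficient of the Chern polynomial, and on $\Mon(D)$ the weight $n$ component of $\nu$ is that coefficient multiplied by $(-1)^{n-1}/(n-1)!$. So the weight $n$ component of $\ol{\ch^q}(y)$ is a nonzero multiple of $\Li_n(x)$.

It remains to see that $y$ has weight $n$ under the equivalence $K_{hP}\simeq\ol\Mot$. By naturality we may assume that $F$ is generated by $x$ over the prime field. If $F$ is finite then $\Li_n(x)=0$. Otherwise $F$ is a number field, $\mathbb{F}_p(t)$, or $\Q(t)$. By \cite{Bor,Qui} and localisation, $H(\Mot)$ then lies in codegrees $0$, $1$, $2$. The Koszul resolution in the proof of Lemma \ref{lem:nakayama} shows the same for $H(\ol\Mot)$. A class of odd degree $2n-1$ therefore has codegree $1$ and weight $n$.
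\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (2)]
By Lemma \ref{lem:flat} and Proposition \ref{prop:retraction}, the cone of the $\Lambda$-linear map $\phi\circ\ch$ has homology in excess $>e$. By Lemma \ref{lem:nakayama} so does the cone of $\ol\phi\circ\ol\ch$. Hence $\ol\ch$ is injective on homology in excess $<e$. It is an isomorphism in weight $0$, so by $(\mathrm{D}_e)$ and Proposition \ref{prop:lift} it is surjective in excess $\leq e$. Thus the cone of $\ol\ch$ has homology in excess $>e$. By Lemma \ref{lem:nakayama} again, so does the cone of $\ch$, and $\ch$ is surjective in excess $e$.
\end{proof}

\section{Specialisation and polylogarithms of small weight}\label{sec:depth}

In this section we prove Theorem \ref{thm:C} and then Theorem \ref{thm:A}. We use the presentation of \cite[Theorem C.a]{KRS1}, by translation invariance, cyclic symmetry, shuffle relations, and decomposition relations. We also use three consequences of it for $n\geq 2$ \cite[\S\S 7.1--7.2]{KRS1}: correlators are invariant under rescaling, $\Cor(a,b,\ldots,b)=0$, and $\Li_n(1/x)=(-1)^{n-1}\Li_n(x)$.

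\subsection{Symbols}

Let $U$ be a vector space with elements $\omega_{ab}=\omega_{ba}$ for distinct $a,b\in\{0,\ldots,n\}$. The universal symbol of \cite[\S 2.6]{KRS1} gives an element $\mathbf{S}(0,\ldots,n)$ of $\coLie_n(U)$, the quotient of $U^{\otimes n}$ by shuffles. It is cyclically symmetric, and its deconcatenation cobracket is given by \eqref{eq:cob}, because both statements hold for symbols of Steinberg correlators.

\begin{lemma}\label{lem:symbol}
Let $\sim$ be an equivalence relation on $\{0,\ldots,n\}$ with at least two classes. Suppose that for $a\not\sim b$ the element $\omega_{ab}$ depends only on the classes of $a$ and $b$. Then $\mathbf{S}(0,\ldots,n)$ is independent of the $\omega_{ab}$ with $a\sim b$.
\end{lemma}

\begin{proof}
The case $n=1$ is vacuous, and for $n\geq 2$ the cobracket is injective on $\coLie_n(U)$. In each term of \eqref{eq:cob}, at most one of the two factors has all its vertices equivalent. The terms having such a factor add up to
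\begin{equation}\label{eq:pairs}
\sum_{[a,b]}\mathbf{S}(a,\ldots,b)\wedge\big(\mathbf{S}(a,b+1,\ldots,a-1)-\mathbf{S}(b,b+1,\ldots,a-1)\big),
\end{equation}
where $[a,b]$ runs over the cyclic intervals of at least two equivalent vertices. By induction each difference vanishes, and the remaining terms do not depend on the $\omega_{ab}$ with $a\sim b$.
\end{proof}

For a tuple $f$ of elements of a field $E$, let $S(f)\in\coLie_n(E^\times)$ be the symbol in which $\omega_{ab}$ is the class of $f_a-f_b$, or the zero vector if $f_a=f_b$. For a tuple over $E(t)$, let $S_t(f)$ be the image of $S(f)$ in $\coLie_n(E(t)^\times/E^\times)$. On words in the letters $t+z$ with $z\in E$, put $\ev[t+z_1|\cdots|t+z_n]=\Cor(0,z_1,\ldots,z_n)$. In this notation, the decomposition relation for nonconstant tuples $x,y$ over $E$ reads
\begin{equation}\label{eq:dec}
\Cor(x)=\Cor(y)+\ev\,S_t(x+ty).
\end{equation}
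Applying it over $E(t)$ to the tuples $x+ty$ and $y$ gives
\begin{equation}\label{eq:dect}
\Cor(x+ty)=\Cor(y)+\ev_t\,S_t(x+ty),
\end{equation}
where $\ev_t[t+z_1|\cdots|t+z_n]=\Cor(0,t+z_1,\ldots,t+z_n)$.

\subsection{Specialisation}

Let $E$ have a discrete valuation with uniformiser $\pi$ and residue field $k$. For a nonconstant tuple $x$ over $E$, let $m$ be the least valuation of the $x_a-x_0$, and let $\ol x$ be the reduction of the tuple $(\pi^{-m}(x_a-x_0))_a$. The following formula is the one used for formal polylogarithms in \cite{CMRR}.

\begin{proposition}\label{prop:sp}
The rule $\Cor(x)\mapsto\Cor(\ol x)$ defines a linear map $\spe\colon\Gon_n(E)\to\Gon_n(k)$.
\end{proposition}

\begin{proof}
For $n=1$ this is the usual map $E^\times\to k^\times$, so let $n\geq 2$. Only the relation \eqref{eq:dec} needs an argument. Translating $x$ and $y$ and multiplying them by powers of $\pi$ does not change the images of its terms. So we may assume that $x$ and $y$ are integral, with reductions $\ol x$ and $\ol y$.

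For $r\in\Z$, give $E(t)$ the Gauss valuation for which $u=t/\pi^r$ is a unit with transcendental reduction. Let $s_r\colon E(t)^\times/E^\times\to k(u)^\times/k^\times$ be the resulting specialisation. It sends $t+z$ to $u+\ol{z/\pi^r}$ if $z$ has valuation $\geq r$, and to zero otherwise. Since $[u|\cdots|u]=0$, a word $w=[t+z_1|\cdots|t+z_n]$ is killed by $s_r$ unless $r$ is the least valuation of the $z_a$. Therefore the rule sends $\ev(w)$ to $\sum_r\ev(s_rw)$.

The specialisation of the tuple $x+ty$ for the $r$th Gauss valuation is $\ol x$ if $r>0$, is $\ol x+u\ol y$ if $r=0$, and is $u\ol y$ if $r<0$. By Lemma \ref{lem:symbol}, $s_rS_t(x+ty)$ is the symbol $S_u$ of this specialisation, which vanishes for $r\neq 0$. So the rule sends the relation \eqref{eq:dec} for $x,y$ to the same relation for $\ol x,\ol y$.
\end{proof}

\begin{proposition}\label{prop:cob}
Formula \eqref{eq:cob} holds for every tuple $y$ over $F$.
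\end{proposition}

\begin{proof}
We may assume that $y$ is nonconstant and $n\geq 2$. As $F$ is infinite, we can choose a tuple $x$ with distinct entries such that the ratios $(x_a-x_b)/(y_a-y_b)$, for the pairs $\{a,b\}$ with $y_a\neq y_b$, are distinct. Then all correlators in \eqref{eq:dect} other than $\Cor(y)$ have distinct arguments, so \eqref{eq:cob} applies to them. Apply $\delta$ to \eqref{eq:dect} and specialise both factors using $\pi=1/t$. This fixes $\delta\,\Cor(y)$.

Each term of $\delta\,\Cor(0,t+z_1,\ldots,t+z_n)$ has a factor containing the entry $0$, and this factor specialises to $\Cor(0,1,\ldots,1)=0$. The left side specialises to the right side of \eqref{eq:cob} for $y$, plus the terms in which $y$ is constant on one factor. These cancel in pairs as in \eqref{eq:pairs}.
\end{proof}

It follows by induction that the unique map of Lie coalgebras $\Gon(E)\to\coLie(E^\times)$ which is the identity in weight $1$ sends $\Cor(f)$ to $S(f)$. We call it the \emph{symbol}. In weights $\geq 2$ it vanishes on $\ker(\delta)$.

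\begin{lemma}\label{lem:linear}
Let $\xi\in\Gon_n(E(t))$ be a linear combination of correlators whose entries are polynomials of degree $\leq 1$ in $t$. If the symbol of $\xi$ vanishes, then $\xi$ comes from $\Gon_n(E)$. It is then equal to its specialisation at $t=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:dect}, each such correlator is congruent to $\ev_t$ of its symbol modulo the image of $\Gon_n(E)$. This also holds trivially when $y$ is constant.
\end{proof}

As a first application, we obtain in $\Gon(F)$ the change of base point formula known for motivic correlators, cf.~\cite[\S 2]{GR}.

\begin{lemma}\label{lem:base}
Let $x_0,\ldots,x_n\in F^\times$ be not all equal, with $x_1,\ldots,x_n$ distinct. Then
\[\Cor(x_0^{-1},\ldots,x_n^{-1})=\sum_{I\subseteq\{0,\ldots,n\}}(-1)^{|I|}\,\Cor(x^I),\]
where $x^I$ is obtained from $x$ by replacing the entries indexed by $I$ with $0$.
\end{lemma}

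\begin{proof}
The case $n=1$ is immediate, and we use induction on $n$, for all fields at once. By Proposition \ref{prop:sp} we may work over $F(t)$ and take $x_0=t$. Extend $\Cor$ multilinearly to formal sums of points, so that the right side is $\Cor(\xi_0,\ldots,\xi_n)$ with $\xi_j=[x_j]-[0]$. In its cobracket, the repeated vertex $j$ contributes
\[[x_j]\otimes[x_j]-[0]\otimes[0]=\xi_j\otimes\xi_j+[0]\otimes\xi_j+\xi_j\otimes[0].\]
The second and third summands give $\sum\Cor([0],\xi_A)\wedge\Cor(\xi_B)$ and $\sum\Cor(\xi_B)\wedge\Cor([0],\xi_A)$. Both sums run over partitions into nonempty cyclic intervals $A,B$ with $|B|\geq 2$, so they cancel. By induction, the two sides of the lemma have the same cobracket.

After multiplying the entries on the left by $t$, Lemma \ref{lem:linear} applies to their difference. At $t=0$ the left side specialises to $\Cor(1,0,\ldots,0)=0$. On the right, the terms for $I$ and $I\cup\{0\}$ cancel, or both vanish.
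\end{proof}

\subsection{Explicit description of $\Gon_4$}

For points $x_1,\ldots,x_7$ of the projective line, write
\[[abcd]=\frac{(x_a-x_b)(x_c-x_d)}{(x_a-x_d)(x_c-x_b)},\qquad[123456]=-\frac{(x_1-x_2)(x_3-x_4)(x_5-x_6)}{(x_2-x_3)(x_4-x_5)(x_6-x_1)}.\]
Goncharov and Rudenko \cite[\S 1.2]{GR} define a vector space $\mathbb{L}_4(F)$ with generators $\{x\}_4$ and $\{x,y\}_{3,1}$ for $x,y\in F^\times$. Their relation $\mathbf{Q}_4$, for seven distinct points, is the sum over cyclic shifts of the indices of
\begin{multline*}
-\{[1234],[4671]\}_{3,1}+\{[1234],[4571]\}_{3,1}-\{[1234],[4561]\}_{3,1}\\
-\{[1246]\}_4+3\{[123456]\}_4.
\end{multline*}
They also impose the specialisations at $t=0$ of the relations over $F(t)$, defined as follows. Suppose $x$ and $y$ have leading terms $ut^a$ and $vt^b$. Then $\{x\}_4$ specialises to $\{u\}_4$ if $a=0$. The symbol $\{x,y\}_{3,1}$ specialises to $\{u,v\}_{3,1}$ if $a=b=0$, to $\{v\}_4$ if $a>0=b$, to $-\{u\}_4$ if $a=0<b$, and to $3\{u/v\}_4$ if $a=b<0$. All other specialisations are zero. The generators model the correlators
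\begin{equation}\label{eq:assign}
\{x\}_4\longmapsto\Li_4(x),\qquad\{x,y\}_{3,1}\longmapsto\Cor(0,0,x,1,y).
\end{equation}

\begin{theorem}[{Goncharov--Rudenko \cite[\S 1.2, \S 2]{GR}}]\label{thm:GR}
Let $F$ be an infinite field.
\begin{enumerate}[(i)]
\item The image of $\mathbf{Q}_4$ under \eqref{eq:assign} has vanishing symbol.
\item The map $\mathbb{L}_4(F)\to\Lambda^2B_2(F)$ given by $\{x\}_4\mapsto 0$ and $\{x,y\}_{3,1}\mapsto\Li_2(x)\wedge\Li_2(y)$ is well-defined, and its kernel is spanned by the $\{x\}_4$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:L4}
The assignment \eqref{eq:assign} defines a surjection $\mathbb{L}_4(F)\to\Gon_4(F)$.
\end{proposition}

\begin{proof}
A shuffle relation gives, for $u,v\neq 0$,
\begin{equation}\label{eq:three}
\Cor(0,0,u,0,v)=-3\,\Cor(0,0,0,u,v)=3\,\Li_4(u/v).
\end{equation}
It follows that \eqref{eq:assign} carries the specialisation rules above to those of Proposition \ref{prop:sp}. To see that the map is well-defined, it thus suffices to show that the image $\xi$ of $\mathbf{Q}_4$ vanishes in $\Gon_4(F(x_1,\ldots,x_7))$, where the $x_a$ are indeterminates.

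Clear denominators in each correlator. For instance, $\{[1234],[4561]\}_{3,1}$ becomes a correlator with nonzero entries
\begin{gather*}
(x_1-x_2)(x_3-x_4)(x_6-x_5),\qquad(x_1-x_4)(x_3-x_2)(x_6-x_5),\\
-(x_4-x_5)(x_6-x_1)(x_3-x_2).
\end{gather*}
In every term, all entries have degree $\leq 1$ in each variable, and this persists under specialising a variable to $0$. By Theorem \ref{thm:GR} (i) and Lemma \ref{lem:linear}, $\xi$ is unchanged if we successively specialise $x_7,\ldots,x_1$ to $0$. In this limit all entries become $0$ or $\pm1$, and each cross-ratio tends to $0$, $1$, or $\infty$. So each term becomes a correlator with three vanishing entries and the others in $\{0,\pm1\}$, or one with only two distinct entries. After a translation, the second kind is of the first kind. By \eqref{eq:three} each term is therefore a multiple of $\Li_4(\pm1)=0$, and $\xi=0$.

For surjectivity, let $\mathscr{D}\subseteq\Gon_4$ be spanned by the correlators with a repeated entry. For distinct $a,b,c,d\in F^\times$, Lemma \ref{lem:base} applied to $(a,a,b,c,d)$ gives
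\[\Cor(0,a,b,c,d)+\Cor(a,0,b,c,d)\in\mathscr{D}.\]
By translation invariance and cyclic symmetry, correlators are alternating modulo $\mathscr{D}$. The signs of the six $(2,2)$-shuffles add up to $2$, so the shuffle relation gives $\mathscr{D}=\Gon_4$.

Now let $p_{ij}$ be the correlator obtained by inserting two zeros into the gaps $i$ and $j$ of a cyclic word $(b,c,d)$. For $\{i,j,k\}=\{1,2,3\}$, shuffling in a single zero gives $2p_{ii}+p_{ij}+p_{ik}=0$, and hence $p_{ij}=p_{kk}-p_{ii}-p_{jj}$. So $\mathscr{D}$ is spanned by the $\Cor(0,0,b,c,d)$. If $bcd\neq 0$, this is the image of $\{b/c,d/c\}_{3,1}$. Otherwise it vanishes or is covered by \eqref{eq:three}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:C} and \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Parts (1) and (2) are Propositions \ref{prop:sp} and \ref{prop:cob}. For (3), the terms of $\ol\Gamma$ of excess $1$, $2$, and $3$ are respectively
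\[\Gon_2,\qquad\Gon_3\oplus\Lambda^2\Gon_2,\qquad\Gon_4\oplus(\Gon_2\otimes\Gon_3)\oplus\Lambda^3\Gon_2.\]
We have $\Gon_2=B_2$ and $\Gon_3=B_3$ by \cite[\S\S 7.2--7.3]{KRS1}; here the three-term relation accounts for $\Li_3(1)$. Let $\ol\delta$ be the cobracket of $\Gon/\Gon_1$. For $x,y\in F^\times$, Proposition \ref{prop:cob} gives the familiar formula, cf.~\cite{CGRR},
\begin{equation}\label{eq:depth2}
\ol\delta\,\Cor(\underbrace{0,\ldots,0}_{n-2},x,1,y)=\sum_{i=2}^{n-2}\Li_i(1/y)\wedge\Li_{n-i}(x).
\end{equation}
Indeed, a factor of weight $\geq 2$ vanishes unless it has two nonzero entries, so only cuts from the middle vertex $1$ contribute.

For $n=4$ the right side is $\Li_2(x)\wedge\Li_2(y)$. So $\Gon_4\to\Lambda^2\Gon_2$ is onto, and hence so is $\Gon_4\otimes\Gon_2\to\Lambda^3\Gon_2$. By Proposition \ref{prop:L4} and Theorem \ref{thm:GR} (ii), the kernel of $\Gon_4\to\Lambda^2\Gon_2$ is $B_4$. For $n=5$, adding the instances of \eqref{eq:depth2} for $y$ and $1/y$ gives $2\,\Li_3(y)\wedge\Li_2(x)$. So $\Gon_5\to\Gon_2\otimes\Gon_3$ is onto. This verifies $(\mathrm{D}_3)$.
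\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:C}, condition $(\mathrm{D}_e)$ holds for $e\leq 3$. Condition $(\mathrm{V}_e)$ is vacuous for $e\leq 2$, and for $e=3$ it is the hypothesis of part (3). Apply Theorem \ref{thm:B} with $e=1,2,3$.
\end{proof}

\begin{corollary}\label{cor:pol}
The inclusion of the polylogarithmic complex \eqref{eq:pol} into $\Gamma(n)$ induces an isomorphism on $H^i$ if $i\geq n-2$ or $n\leq 4$. In these cases Theorem \ref{thm:A} holds with $H^i(\Gon(F))_n$ replaced by the cohomology of \eqref{eq:pol}.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:cob}, $\delta\,\Li_m(x)=\pm\Li_{m-1}(x)\wedge x$ for $m\geq 3$. So the complexes \eqref{eq:pol} form a dg $\Lambda$-submodule $\Pi=\Lambda\otimes(\Q\oplus\bigoplus_{m\geq 2}B_m)$ of $\Gamma$, and $\ol\Pi=\Q\oplus\bigoplus_mB_m$ has zero differential. The map $\ol\Pi\to\ol\Gamma$ is injective on homology, and by $(\mathrm{D}_3)$ it is surjective in excess $\leq 3$. By Lemma \ref{lem:nakayama}, the homology of $\Gamma/\Pi$ lies in excess $\geq 4$. This gives the claim in excess $\leq 2$. It also gives the claim for $n\leq 4$, where all of $\Gamma(n)$ has excess $\leq 3$.
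\end{proof}

\end{document}
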